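\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\eps}{{\varepsilon}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\divg}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\G}{{\mathcal G}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{maintheorem}[theorem]{Main Theorem}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Harmonicity as determined by the mean curvature of horospheres]
{Harmonicity of Hadamard manifolds as determined by the mean curvature of horospheres}
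\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that a Hadamard manifold whose horospheres all have the same constant
mean curvature is a harmonic space. Thus, in nonpositive curvature, asymptotic
harmonicity and harmonicity are equivalent. No compact quotient, homogeneity, or
restriction on the dimension is assumed. In particular, such a manifold is
Einstein, and it is symmetric if its dimension is at most five. We obtain the
same conclusions without any curvature assumption if the horospheres are uniformly convex.
For the proof we determine the leading coefficient in the radial expansion of the
resolvent of the Laplace operator at infinity and average it over the unit
sphere. This produces a spectral quantity which differs from the volume of a geodesic
ball by a squared norm, and two evaluations of this norm force it to vanish.
\end{abstract}

\maketitle

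\section{Introduction}
\label{sec:intro}

\noindent
A Riemannian manifold is called {\it harmonic\/} if, in polar coordinates around
any point, its volume density depends on the radius alone. Equivalently, its small
geodesic spheres have constant mean curvature. This condition is very restrictive.
Expanding it in powers of the radius, one obtains infinitely many curvature
identities, the first of which is the Einstein condition; see Chapter~6 of~\cite{Be}.
Examples are the flat spaces, the symmetric spaces of rank one, and the solvable Lie groups
found by Damek and Ricci~\cite{DR}. The simply connected noncompact ones among these examples are
{\it Hadamard manifolds}, that is, they are complete, simply connected, and of
nonpositive sectional curvature.

A weaker condition arises if only spheres of infinite radius are considered.
Let $M$ be a complete, simply connected manifold of dimension $n\ge2$ without conjugate
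points. The {\it Busemann function\/} of a unit vector~$v$ with geodesic~$\gamma_v$ is
$$
b_v(x):=\lim_{t\to\infty}\bigl(d(x,\gamma_v(t))-t\bigr),
$$
and its level sets are called {\it horospheres}. The manifold~$M$ is
{\it asymptotically harmonic\/} if all~$b_v$ are of class~$C^2$ (which is automatic
for Hadamard manifolds) and there is a constant $h\ge0$ such that
$$
\Delta b_v=h\quad\text{for every unit vector }v.
$$
Here and below, $\Delta=\divg\circ\nabla$. In other words, all horospheres have
constant mean curvature~$h$. This notion goes back to Ledrappier~\cite{Le}.

Every complete, simply connected, noncompact harmonic space is asymptotically
harmonic~\cite{RS}. Whether the converse holds is a long-standing question, which has
been open even for pinched negative curvature; see \cite{CS} and the
survey~\cite{Kn16} for the background. The difficulty is that there is no longer a
radius in which to expand. It was not even known whether the Einstein condition follows.

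Affirmative answers have been obtained under additional assumptions of three kinds.
If $M$ is negatively curved and has a compact quotient, then $M$ is symmetric by the
combined work of Foulon and Labourie~\cite{FL}, Benoist, Foulon, and Labourie~\cite{BFL},
and Besson, Courtois, and Gallot~\cite{BCG}; Zimmer~\cite{Zi} extended this to
further classes of compact manifolds, including the nonpositively curved ones.
Heber~\cite{He} settled the case of homogeneous Einstein manifolds.
Finally, the three-dimensional case was treated by Heber, Knieper, and Shah~\cite{HKS} and by
Schroeder and Shah~\cite{SS}.

Without such assumptions, the results closest to ours are the following.
Castillon and Sambusetti~\cite{CS} showed that in strictly negative curvature, the volume
density is asymptotic to a multiple of~$e^{hr}$ along each geodesic, and that a
mean value property holds in the limit of infinite radius. Knieper and Peyerimhoff~\cite{KP}
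proved that if the curvature tensor and its covariant derivative are bounded, then rank one,
the Anosov property, Gromov hyperbolicity, and purely exponential volume growth are equivalent.
These results say that $M$ resembles a harmonic space at infinity. We prove that
it is one:

\begin{maintheorem}
\label{thm:main}
Every asymptotically harmonic Hadamard manifold is harmonic.
\end{maintheorem}

We will deduce this from a theorem in which the sign of the curvature plays no role.

\begin{theorem}
\label{thm:convex}
Let $(M,g)$ be asymptotically harmonic. Assume that there exists $a>0$ such that
\begin{equation}
\label{eq:convex}
\Hess b_v\ge a\,(g-db_v\otimes db_v)\quad\text{for every unit vector }v.
\end{equation}
Then $M$ is harmonic.
\end{theorem}

Harmonic spaces of dimension at most four are locally symmetric (see~\cite{Be}), and
those of dimension five have constant curvature by a theorem of Nikolayevsky~\cite{Ni}.
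We therefore obtain:

\begin{corollary}
\label{cor:main}
Let $M$ be an asymptotically harmonic manifold which has nonpositive curvature or
satisfies~\eqref{eq:convex}. Then $M$ is Einstein. If $\dim M\le5$, then $M$ is,
up to scaling, a euclidean space, a real hyperbolic space, or the complex hyperbolic plane.
\end{corollary}

We do not settle the question for manifolds which have some positive curvature and
also violate~\eqref{eq:convex}; see Remark~\ref{rem:open}.

Our strategy has a loose parallel in the work of Arias-Marco and Schueth~\cite{AS} on the spectra
of small geodesic spheres in harmonic spaces. They derive radial expansions from the Riccati
equation, average the decisive coefficient over the unit sphere, and compare the resulting
spectral invariant with the value predicted by the volume function. The discrepancy turns out to be a
multiple of a squared norm, in their case of $|\nabla R|^2$. We use none of their formulas,
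but our proof has three similar steps, at $r=\infty$ instead of $r=0$. The coefficient
is now the leading term of the resolvent (Proposition~\ref{prop:coeff}). Its mean value version is a
Plancherel formula (Proposition~\ref{prop:planch}). The spectral invariant is
the squared norm of a certain superposition~$k$ of waves issuing from a point~$o$, and we find that
$$
\vol B_r(o)-\|k\|^2=\|\chi-k\|^2=\|k\|^2-\vol B_r(o),
$$
where $\chi$ is the characteristic function of the ball~$B_r(o)$. Hence $\chi=k$, and
harmonicity follows.

Several other ingredients have predecessors. The last step is a continuous
analog of the spectral excess theorem of Fiol and Garriga~\cite{FG} for distance-regular graphs.
For manifolds already known to be harmonic and of purely exponential volume growth, the Plancherel formula
is due to Biswas, Knieper, and Peyerimhoff~\cite{BKP}; our derivation follows the usual pattern of stationary
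scattering theory. Lemma~\ref{lem:radiation} rests on a Rellich type
identity with a growing weight, in the spirit of~\cite{DaR}, and Lemma~\ref{lem:green}
replaces the boundary Harnack estimates of \cite{AnS} and~\cite{An}. The construction of flats
in Section~\ref{sec:proof} is that of Ballmann, Brin, and Eberlein~\cite{BBE}. For harmonic
spaces without focal points, the absence of higher rank was proved by Knieper~\cite{Kn12} in a different way.

This paper is organized as follows:

Section~\ref{sec:prelim} contains the consequences of the Riccati equation which we need.

In Section~\ref{sec:resolvent} we study the resolvent along geodesic rays under the
assumption~\eqref{eq:convex}. The goal is Proposition~\ref{prop:coeff}, which identifies the
leading coefficient, with error bounds that stay uniform up to the spectrum.

In Section~\ref{sec:convex} we average this coefficient and prove Theorem~\ref{thm:convex}.

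In Section~\ref{sec:proof} we show that a nonflat asymptotically harmonic Hadamard manifold
satisfies~\eqref{eq:convex}, which completes the proof of the Main Theorem~\ref{thm:main}.

\section{Preliminaries}
\label{sec:prelim}

\subsection{Busemann functions and the volume density}\

\noindent
Throughout the paper, $M$ is an asymptotically harmonic manifold of dimension $n\ge2$, and
$$
m:=n-1,\qquad \rho:=h/2.
$$
We write $SM$ for the unit tangent bundle and $S_xM$ for its fibers. By elliptic regularity,
the Busemann functions are smooth. They satisfy $|\nabla b_v|=1$ and $b_v(\gamma_v(t))=-t$
for all $t\in\R$. In particular, $\nabla b_v=-\dot\gamma_v$ along~$\gamma_v$, and
$|b_v|\le d(x,\cdot)$ for $v\in S_xM$.

If $F$ is a smooth function with $|\nabla F|=1$, then the integral curves of $\nabla F$ are
geodesics. Along them, the endomorphism $S=\Hess F$ of $(\nabla F)^\perp$ satisfies the Riccati equation
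\begin{equation}
\label{eq:riccati}
S'+S^2+R(\,\cdot\,,\nabla F)\nabla F=0.
\end{equation}
This applies to Busemann functions and to the distance from a point.

For $v\in SM$, let $A_v$ be the Jacobi tensor on $\dot\gamma_v^\perp$ with $A_v(0)=0$ and
$A_v'(0)=\Id$. We put
$$
\theta_v(r):=\det A_v(r),\qquad \sigma_v(r):=A_v'(r)A_v(r)^{-1},\qquad
U_v(r):=\Hess b_v|_{\dot\gamma_v(r)^\perp}.
$$
Thus $\theta_v(r)\,dr\,dv$ is the volume element in polar coordinates, $\sigma_v(r)$ is the
shape operator of the geodesic sphere at~$\gamma_v(r)$, and $\theta_v'/\theta_v=\Tr\sigma_v$.
Harmonicity means that, for each point~$o$, the function $\theta_v$ is the same for all $v\in S_oM$.

\begin{lemma}
\label{lem:basic}
{\rm(i)} If all Busemann functions are convex, then $\Ric\ge-h^2g$.

{\rm(ii)} For all $v\in SM$ and $r>0$ we have $\theta_v(r)\det\bigl(\sigma_v(r)+U_v(r)\bigr)=e^{hr}$.
\end{lemma}

\begin{proof}
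(i) The trace of~\eqref{eq:riccati} gives $\Ric(v,v)=-\Tr(U_v(0)^2)$. If $U_v(0)\ge0$,
this is at least $-(\Tr U_v(0))^2=-h^2$.

(ii) Let $Z$ be the solution of $Z'=-U_vZ$, $Z(0)=\Id$. Then $Z$ is a Jacobi tensor, and
$\det Z(r)=e^{-hr}$. The Wronskian $Z^*A_v'-(Z')^*A_v=Z^*(\sigma_v+U_v)A_v$ is constant,
hence equal to~$\Id$. Now take determinants.
\end{proof}

For a Busemann function $b$ and $s\in\C$ we have $\Delta e^{-sb}=s(s-h)e^{-sb}$.
In terms of the self-adjoint operator
$$
H:=-\Delta-\rho^2
$$
on $L^2(M)$, this reads
\begin{equation}
\label{eq:eigen}
He^{-(\rho+z)b}=-z^2e^{-(\rho+z)b}\qquad(z\in\C).
\end{equation}
The case $z=0$ provides a positive solution of $Hu=0$, so $H\ge0$. Consequently, the resolvent
$$
\G_z:=(H+z^2)^{-1}
$$
is defined and holomorphic for $\Re z>0$.

\subsection{Geodesic spheres in the presence of uniformly convex horospheres}\

\noindent
From here to the end of Section~\ref{sec:convex} we assume~\eqref{eq:convex}.
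Note that then $h\ge ma\ge a$.

\begin{lemma}
\label{lem:spheres}
{\rm(i)} For all $v\in SM$ and $r>0$,
$$
\sigma_v(r)\ge a\Id\qquad\text{and}\qquad 0\le\Tr\sigma_v(r)-h\le\frac{2am}{e^{2ar}-1}.
$$

{\rm(ii)} For each $\delta>0$ there is $c_\delta>0$ such that $\theta_v(r)\ge c_\delta e^{hr}$
for all $v\in SM$ and $r\ge\delta$. For each $o\in M$ there is a positive continuous function~$\kappa$
on $S_oM$ such that, uniformly for $v\in S_oM$ and $r\ge\delta$,
$$
e^{-hr}\theta_v(r)=\kappa(v)+O(e^{-2ar}).
$$

{\rm(iii)} Let $\gamma$ be a unit speed geodesic, and let $F$ be a Busemann function or the
distance from a point other than~$\gamma(0)$. If $(F\circ\gamma)'(0)\ge0$, then the function
$\ell(t):=t-F(\gamma(t))+F(\gamma(0))$ satisfies $0\le\ell'(t)\le2e^{-2at}$ for $t\ge0$.
In particular, $0\le\ell\le1/a$ on $[0,\infty)$.
\end{lemma}

\begin{proof}
(i) We have $d(\gamma_v(0),\cdot)\ge b_{-v}$, with equality on the ray $\gamma_v([0,\infty))$.
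Let $V$ be the Hessian of~$b_{-v}$ on $\dot\gamma_v^\perp$. Then $E:=\sigma_v-V\ge0$, which
proves the two lower bounds. By~\eqref{eq:riccati}, $E'=-E^2-VE-EV$. Hence
$\tau:=\Tr E=\Tr\sigma_v-h$ satisfies $\tau'\le-\tau^2/m-2a\tau$. The function
$2am/(e^{2ar}-1)$ solves the corresponding equation and tends to~$\infty$ as $r\downarrow0$,
so it is an upper bound for~$\tau$.

(ii) For $r\ge\delta$, the positive endomorphism $\sigma_v+U_v$ has uniformly bounded trace
by~(i). So the first statement follows from Lemma~\ref{lem:basic}(ii). The second one follows by
integrating $(\log(e^{-hr}\theta_v))'=\tau$.

(iii) By \eqref{eq:convex} and~(i), the function $\beta:=(F\circ\gamma)'$ satisfies
$\beta'\ge a(1-\beta^2)$ and $|\beta|\le1$. Thus $1\ge\beta(t)\ge\tanh(at)\ge1-2e^{-2at}$.
\end{proof}

\section{Radial asymptotics of the resolvent}
\label{sec:resolvent}

\noindent
We fix a point $o\in M$. For a compactly supported function $f\in L^2(M)$ we define
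$$
\hat f(z,v):=\int_M f\,e^{-(\rho+z)b_v}\qquad(z\in\C,\ v\in S_oM).
$$
This function is entire in~$z$, Borel measurable in~$v$, and bounded when $z$ stays bounded.
Our aim is to show that $\hat f(z,v)$ is the leading coefficient of $\G_zf$ along~$\gamma_v$,
up to a factor which does not depend on~$v$. We first do this for large real~$z$, where the maximum principle
is available.

\begin{lemma}
\label{lem:green}
There is $z_0>0$ such that for each real $z\ge z_0$ there exists $c(z)\in\R$ with
$$
\lim_{r\to\infty}e^{(\rho+z)r}(\G_zf)(\gamma_v(r))=c(z)\hat f(z,v)
$$
for all $f\in C_c^\infty(M)$ and all $v\in S_oM$.
\end{lemma}

\begin{proof}
Put $s:=\rho+z$, and assume that $s\ge\max\{2h,\,na/2,\,h^2/a\}$. Then $\G_z$ is the inverse of
$-\Delta+s(s-h)$, where $s(s-h)>0$. Its kernel $G(x,y)$ is positive, symmetric, and smooth off the diagonal. It is
the increasing limit of the Dirichlet Green functions of an exhaustion of~$M$, and it satisfies
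$\int_MG(\cdot,y)\le1/(s(s-h))$. In this proof, $C$ denotes constants which may depend on~$z$,
but not on points or vectors.

\smallskip
{\it Step 1: An upper bound.}
The Ricci curvature is bounded below by Lemma~\ref{lem:basic}(i). We apply the gradient estimate of Cheng and
Yau~\cite{CY} to the function $G(x,y)\cos\bigl(t\sqrt{s(s-h)}\bigr)$ of $(x,t)\in M\times\R$,
which is harmonic for $x\neq y$ and positive for small~$|t|$. This gives
\begin{equation}
\label{eq:CY}
|\nabla_xG(x,y)|\le C\,G(x,y)\qquad\text{if }d(x,y)\ge1/2.
\end{equation}
By Lemma~\ref{lem:spheres}(ii), the volume of balls of radius $1/2$ has a positive lower bound.
Together with \eqref{eq:CY} and the bound on $\int_MG(\cdot,y)$, this yields $G(x,y)\le C$ for $d(x,y)=1$.
Let $r:=d(\cdot,y)$. Since $\Delta r\ge h$, we have $\Delta e^{-sr}\le s(s-h)e^{-sr}$. The
maximum principle, applied to the Dirichlet Green functions, now shows that
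\begin{equation}
\label{eq:upper}
G(x,y)\le Ce^{-sd(x,y)}\qquad\text{if }d(x,y)\ge1.
\end{equation}

\smallskip
{\it Step 2: A gradient bound.}
Let $\Gamma(x,y):=e^{sd(x,y)}G(x,y)$. We claim that
\begin{equation}
\label{eq:gradGamma}
|\nabla_x\Gamma(x,y)|+|\nabla_y\Gamma(x,y)|\le Ce^{-ad(x,y)/2}\qquad\text{if }d(x,y)\ge1.
\end{equation}
By symmetry it is enough to estimate the first term. Fix $y\in M$ and $u\in S_yM$, and put
$b:=b_{-u}$, $r:=d(\cdot,y)$, and $\Omega:=\{b\ge1\}$. Since $b\le r$, it follows from \eqref{eq:CY}
and~\eqref{eq:upper} that the functions
$$
w:=e^{sb}G(\cdot,y)\qquad\text{and}\qquad Q:=|\nabla w|^2
$$
are at most~$C$ on~$\Omega$. There we have $Lw=0$, where $L:=\Delta-2s\langle\nabla b,\nabla\,\cdot\,\rangle$.
Bochner's formula gives
$$
\tfrac12LQ=|\Hess w|^2+\Ric(\nabla w,\nabla w)+2s\Hess b\,(\nabla w,\nabla w).
$$
Write $p:=\langle\nabla b,\nabla w\rangle$. Then $|\Hess w|^2\ge(\Delta w)^2/n=4s^2p^2/n\ge2sa\,p^2$.
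With \eqref{eq:convex} we obtain
$$
\tfrac12LQ\ge2sa\,p^2-h^2Q+2sa(Q-p^2)\ge sa\,Q.
$$
On the other hand, $Le^{-ab}=(a^2-ah+2sa)e^{-ab}\le2sa\,e^{-ab}$. Moreover, $Lr$ is bounded on~$\Omega$
by Lemma~\ref{lem:spheres}(i), so $\Xi:=r+C_1$ satisfies $L\Xi\le2sa\,\Xi$ on~$\Omega$ if $C_1>0$ is large.
Choose $C_2$ such that $Q\le C_2e^{-a}$ on~$\Omega$, and let $\eta>0$. The function
$$
\phi:=Q-C_2e^{-ab}-\eta\,\Xi
$$
is negative on $\partial\Omega$ and outside a compact subset of~$\Omega$, and $L\phi\ge2sa\,\phi$.
So it cannot have a positive maximum. Letting $\eta\downarrow0$, we get $Q\le C_2e^{-ab}$ on~$\Omega$.
Along $\gamma_u([1,\infty))$ we have $b=r$ and $\nabla b=\nabla r$, hence $\nabla w=\nabla\Gamma(\cdot,y)$.
Since $u$ was arbitrary, \eqref{eq:gradGamma} follows.

\smallskip
{\it Step 3: The limit is independent of the direction.}
By~\eqref{eq:gradGamma}, the limit of $\Gamma(\gamma_v(r),o)$ as $r\to\infty$ exists for each $v\in S_oM$.
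Given $v,v'\in S_oM$, choose $u\in S_oM$ with $\langle u,v\rangle\le0$ and $\langle u,v'\rangle\le0$.
Let $r$ be large, and put $x:=\gamma_v(r)$, $x':=\gamma_{v'}(r)$. By Lemma~\ref{lem:spheres}(iii),
both points have distance at least $r+t-1/a$ from $\gamma_u(t)$ for all $t\ge0$. Integrating
\eqref{eq:gradGamma} along~$\gamma_u$, we find
$$
|\Gamma(x,o)-\Gamma(x,\gamma_u(t))|+|\Gamma(x',o)-\Gamma(x',\gamma_u(t))|\le Ce^{-ar/2}.
$$
Integrating it along the broken geodesic from $x$ through~$o$ to~$x'$, we see that
$\Gamma(x,\gamma_u(t))-\Gamma(x',\gamma_u(t))\to0$ as $t\to\infty$.
Thus $|\Gamma(x,o)-\Gamma(x',o)|\le Ce^{-ar/2}$, and the limits for $v$ and~$v'$ agree.
Call their common value~$c(z)$.

Again by~\eqref{eq:gradGamma}, $\Gamma(\gamma_v(r),y)\to c(z)$ uniformly for $y$ in compact sets. Therefore,
$$
e^{sr}(\G_zf)(\gamma_v(r))=\int_M\Gamma(\gamma_v(r),y)\,e^{-s(d(\gamma_v(r),y)-r)}f(y)\,dy
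$$
converges to $c(z)\hat f(z,v)$.
\end{proof}

In order to reach the spectrum of~$H$, we need an estimate which does not deteriorate as
$\Re z\downarrow0$. Since the mean curvature of the horospheres is exactly constant, the
following computation produces no error terms.

\begin{lemma}
\label{lem:radiation}
Let $b$ be a Busemann function, $f\in C_c^\infty(M)$, $\eps:=\Re z>0$, $s:=\rho+z$, and $u:=\G_zf$. Then
$$
\int_Me^{(a+2\eps)b}\,|\nabla u+su\nabla b|^2\le\frac4{a^2}\int_Me^{(a+2\eps)b}\,|f|^2.
$$
\end{lemma}

\begin{proof}
We extend the metric and $\Hess b$ complex bilinearly. Put
$$
X:=\nabla b,\qquad Y:=\nabla u+suX,\qquad p:=\langle Y,X\rangle,\qquad Y^\perp:=Y-pX.
$$
The function $u$ is smooth and lies in $W^{1,2}(M)$, so $Y$ is square integrable.
From $\Delta u=s(s-h)u-f$ and $\divg X=h$ we get, in an orthonormal frame,
$$
\divg Y=sp-f,\qquad \nabla_iY_j-\nabla_jY_i=s(Y_iX_j-Y_jX_i).
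$$
It follows that
\begin{align*}
\divg(\bar pY)&=\bar p\,(sp-f)+\Hess b\,(Y,\bar Y)+\sum_{i,j}Y_iX_j\nabla_i\bar Y_j\\
&=s|p|^2-\bar pf+\Hess b\,(Y,\bar Y)+\langle Y,\nabla_X\bar Y\rangle+\bar s\,(|Y|^2-|p|^2).
\end{align*}
Also, $\divg(\frac12|Y|^2X)=\Re\langle Y,\nabla_X\bar Y\rangle+\rho|Y|^2$, and $\Re s=\rho+\eps$.
So the real vector field $T:=\Re(\bar pY)-\frac12|Y|^2X$ satisfies
$$
\divg T=\eps|Y|^2+\Hess b\,(Y,\bar Y)-\Re(\bar pf),\qquad
\langle T,X\rangle=\tfrac12\bigl(|p|^2-|Y^\perp|^2\bigr).
$$
Let $N$ be larger than the maximum of~$b$ on the support of~$f$, and put
$\Theta:=e^{(a+2\eps)\min\{b,N\}}$. On $\{b<N\}$ we have, by~\eqref{eq:convex},
$$
\divg(\Theta T)\ge\Theta\Bigl(\bigl(2\eps+\tfrac a2\bigr)|p|^2+\tfrac a2|Y^\perp|^2-|f||Y|\Bigr)
\ge\Theta\Bigl(\tfrac a2|Y|^2-|f||Y|\Bigr),
$$
while $\divg(\Theta T)\ge0$ on $\{b>N\}$. The vector field $\Theta T$ is locally Lipschitz. Both it and its
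divergence are integrable, because $\Theta$, $\nabla\Theta$, and $\Hess b$ are bounded. Since $M$ is
complete, $\int_M\divg(\Theta T)=0$. By the Cauchy-Schwarz inequality we conclude that
$\int_{\{b<N\}}\Theta|Y|^2\le\frac4{a^2}\int_M\Theta|f|^2$. Now let $N\to\infty$.
\end{proof}

Fix $v_0\in S_oM$ and put $b_\pm:=b_{\mp v_0}$, so that $\nabla b_\pm(o)=\pm v_0$. Choose $\delta>0$
such that $|\nabla b_+-\nabla b_-|\ge1$ on~$B_\delta(o)$. We can now prove the main result of this section.

\begin{proposition}
\label{prop:coeff}
The function $c$ has an extension to the half-plane $\Re z>0$ with the following properties.
Let $\mathcal K$ be a bounded subset of this half-plane, and let $f\in C_c^\infty(M)$. Then $c$ is bounded
on~$\mathcal K$, and there is a constant~$C$ such that for all $z\in\mathcal K${\rm:}
\begin{itemize}
\item[(i)] $\|\G_zf\|_{L^2(B_\delta(o))}\le C$.
\item[(ii)] For all $r\ge\delta$,
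$$
\int_{S_oM}\bigl|e^{(\rho+z)r}(\G_zf)(\gamma_v(r))-c(z)\hat f(z,v)\bigr|^2\,dv\le Ce^{-ar}.
$$
\end{itemize}
\end{proposition}

\begin{proof}
Write $s:=\rho+z$, $u:=\G_zf$, $Y_\pm:=\nabla u+su\nabla b_\pm$, and $w_\pm:=e^{sb_\pm}u$, so that
$\nabla w_\pm=e^{sb_\pm}Y_\pm$. All bounds below are uniform for $z\in\mathcal K$. By Lemma~\ref{lem:radiation},
\begin{equation}
\label{eq:wbound}
\int_Me^{(a-h)b_\pm}|\nabla w_\pm|^2\le C.
\end{equation}
In particular, $Y_+$ and $Y_-$ are bounded in $L^2(B_\delta(o))$. Their difference is
$su(\nabla b_+-\nabla b_-)$, and $|s|\ge\rho>0$. This proves~(i).

Consequently, $w_\pm$ is bounded in $W^{1,2}(B_\delta(o))$, and hence in $L^2$ of the boundary of this ball.
Let $w_\pm(r)\in L^2(S_oM)$ denote the function $v\mapsto w_\pm(\gamma_v(r))$. Using $a\le h$,
$b_\pm\le d(o,\cdot)$, and Lemma~\ref{lem:spheres}(ii), we deduce from~\eqref{eq:wbound} that
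$$
\int_\delta^\infty e^{ar}\,\|\partial_rw_\pm(r)\|_{L^2(S_oM)}^2\,dr\le C.
$$
So $w_\pm(r)$ is bounded in $L^2(S_oM)$ for $r\ge\delta$ and converges there as $r\to\infty$, with error at most $Ce^{-ar/2}$.
On the hemisphere $\{\pm\langle v,v_0\rangle\ge0\}$ we write
$$
e^{sr}u(\gamma_v(r))=e^{s\,(r-b_\pm(\gamma_v(r)))}\,w_\pm(\gamma_v(r)).
$$
By Lemma~\ref{lem:spheres}(iii), the first factor on the right is bounded and converges uniformly on this hemisphere,
with error at most $Ce^{-2ar}$. Therefore there is $W_z^f\in L^2(S_oM)$ such that
$$
\|W^f_z\|_{L^2(S_oM)}\le C,\qquad
\int_{S_oM}\bigl|e^{sr}u(\gamma_v(r))-W^f_z(v)\bigr|^2\,dv\le Ce^{-ar}\quad(r\ge\delta).
$$

It remains to identify $W^f_z$. For fixed~$r$, the function $v\mapsto e^{sr}u(\gamma_v(r))$ depends
holomorphically on~$z$ as an element of $L^2(S_oM)$. Since the convergence is locally uniform in~$z$,
the same is true for~$W^f_z$. For real $z\ge z_0$ we have $W^f_z=c(z)\hat f(z,\cdot)$ by Lemma~\ref{lem:green}.
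Thus, for any $f,\varphi\in C_c^\infty(M)$, the identity
$$
W^f_z(v)\int_{S_oM}\hat\varphi(z,v')\,dv'=\hat f(z,v)\int_{S_oM}W^\varphi_z(v')\,dv'
$$
holds in $L^2(S_oM)$ for real $z\ge z_0$, and hence whenever $\Re z>0$. Choose $\varphi\ge0$ with $\int_M\varphi=1$ and with
support so close to~$o$ that $|\hat\varphi-1|\le1/2$ on $\mathcal K\times S_oM$. For $z\in\mathcal K$ we obtain
$$
W^f_z=c(z)\hat f(z,\cdot)\quad\text{for all }f,\qquad\text{where}\quad
c(z):=\frac{\int W^\varphi_z(v')\,dv'}{\int\hat\varphi(z,v')\,dv'}.
$$
This function $c$ is bounded on~$\mathcal K$. The first equation determines $c(z)$ uniquely, so $c(z)$ depends neither
on~$\varphi$ nor on~$\mathcal K$.
\end{proof}

\section{Manifolds with uniformly convex horospheres}
\label{sec:convex}

\noindent
We begin by integrating Proposition~\ref{prop:coeff} over~$M$. Let $\kappa$ be the function from
Lemma~\ref{lem:spheres}(ii), and define a probability measure~$\mu$ on $S_oM$ by
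$$
d\mu:=\kappa_0^{-1}\kappa(v)\,dv,\qquad\kappa_0:=\int_{S_oM}\kappa(v)\,dv.
$$

\begin{proposition}
\label{prop:planch}
There is a locally bounded measurable function $\omega\ge0$ on $(0,\infty)$ such that for all
$f,\varphi\in C_c^\infty(M)$ and all bounded Borel functions $\psi$ on $[0,\infty)$,
\begin{equation}
\label{eq:planch}
\bigl\langle\psi(\sqrt H)f,\varphi\bigr\rangle_{L^2(M)}=\int_0^\infty\psi(\lambda)
\Bigl(\int_{S_oM}\hat f(i\lambda,v)\,\overline{\hat\varphi(i\lambda,v)}\,d\mu(v)\Bigr)\omega(\lambda)\,d\lambda.
\end{equation}
In particular, every compactly supported $f\in L^2(M)$ satisfies
\begin{equation}
\label{eq:norm}
\|f\|^2=\int_0^\infty\int_{S_oM}|\hat f(i\lambda,v)|^2\,d\mu(v)\,\omega(\lambda)\,d\lambda.
\end{equation}
\end{proposition}

\begin{proof}
Let $f\in C_c^\infty(M)$ and $z=\eps+i\lambda$ with $\eps>0$. In polar coordinates, the integral of $|\G_zf|^2$
over the complement of $B_\delta(o)$ equals
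$$
\int_\delta^\infty e^{-2\eps r}\int_{S_oM}\bigl|e^{(\rho+z)r}(\G_zf)(\gamma_v(r))\bigr|^2\,e^{-hr}\theta_v(r)\,dv\,dr.
$$
By Proposition~\ref{prop:coeff} and Lemma~\ref{lem:spheres}(ii), we conclude that
\begin{equation}
\label{eq:mass}
2\eps\,\|\G_zf\|^2=\kappa_0\,|c(z)|^2\int_{S_oM}|\hat f(z,v)|^2\,d\mu(v)+O(\eps),
\end{equation}
uniformly for bounded~$z$.

Let $\nu_f$ be the spectral measure of $\sqrt H$ associated with~$f$. Then
$$
\|\G_zf\|^2=\int_{[0,\infty)}\frac{d\nu_f(t)}{(\eps^2+(\lambda-t)^2)(\eps^2+(\lambda+t)^2)}.
$$
Taking $\lambda=0$ and using~\eqref{eq:mass}, we get $\nu_f(\{0\})\le\eps^4\|\G_\eps f\|^2=O(\eps^3)$. So
$\nu_f(\{0\})=0$. Moreover, the Poisson kernel is an approximate identity, so for $\psi\in C_c((0,\infty))$ we have
$$
\int\psi\,d\nu_f=\lim_{\eps\downarrow0}\int_0^\infty\psi(\lambda)\,\frac{4\lambda^2\eps}\pi\,
\|\G_{\eps+i\lambda}f\|^2\,d\lambda.
$$
Since $c$ is bounded on bounded sets, there is a sequence $\eps_j\downarrow0$ such that the functions
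$\lambda\mapsto\frac2\pi\kappa_0\lambda^2|c(\eps_j+i\lambda)|^2$ converge, in the weak-$*$ topology of
$L^\infty$ on each bounded interval, to some $\omega\ge0$. This function does not depend on~$f$.
Inserting~\eqref{eq:mass}, we obtain
$$
d\nu_f(\lambda)=\Bigl(\int_{S_oM}|\hat f(i\lambda,v)|^2\,d\mu(v)\Bigr)\omega(\lambda)\,d\lambda.
$$
Polarization gives~\eqref{eq:planch}. For~\eqref{eq:norm}, approximate $f$ in $L^2(M)$ by smooth functions
supported in a fixed ball, and note that their transforms converge pointwise to~$\hat f$.
\end{proof}

The next lemma says that the transform~$\hat f$ can be averaged over the unit sphere without
increasing the radius of the support of~$f$.

\begin{lemma}
\label{lem:average}
Let $f\in L^2(M)$ be real-valued and supported in the closed ball $\overline{B_r(o)}$, and put
$$
\Phi(z):=\int_{S_oM}\hat f(z,v)\,d\mu(v).
$$
Then there is a real-valued $k\in L^2(M)$, supported in $\overline{B_r(o)}$, such that
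$\hat k(z,v)=\Phi(z)$ for all $z\in\C$ and all $v\in S_oM$.
\end{lemma}

\begin{proof}
Choose $\varphi_j\in C_c^\infty(B_{1/j}(o))$ with $\varphi_j\ge0$ and $\int_M\varphi_j=1$. Then
$\hat\varphi_j\to1$, uniformly for bounded~$z$, and $|\hat\varphi_j(i\lambda,v)|\le e^\rho$ for $\lambda\in\R$.

We first show that $\Phi$ is even. If $f_1\in C_c^\infty(M)$ and $\psi$ are real-valued, then
$\langle\psi(\sqrt H)f_1,\varphi_j\rangle$ is real. By~\eqref{eq:planch}, the real analytic function
$$
\R\ni\lambda\longmapsto\int_{S_oM}\hat f_1(i\lambda,v)\,\overline{\hat\varphi_j(i\lambda,v)}\,d\mu(v)
$$
is real almost everywhere on $\{\omega>0\}$. This set has positive measure by~\eqref{eq:norm},
so the function is real on all of~$\R$. Letting $j\to\infty$ and $f_1\to f$, we see that
$\Phi(i\lambda)$ is real. Hence $\Phi(-i\lambda)=\overline{\Phi(i\lambda)}=\Phi(i\lambda)$, and the entire function $\Phi$ is even.

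Let $\nu$ be the image of the finite signed measure $f(x)e^{-\rho b_v(x)}\,dx\,d\mu(v)$ under the map
$(x,v)\mapsto b_v(x)$. Then $\nu$ is supported in $[-r,r]$, and $\Phi(z)=\int e^{-zt}\,d\nu(t)$.
Since $\Phi$ is even, we have $\Phi(z)=\int\cosh(zt)\,d\nu(t)$. Define
$$
k_j:=\int_{[-r,r]}\cos(t\sqrt H)\,\varphi_j\;d\nu(t).
$$
The function $\cos(t\sqrt H)\varphi_j$ solves the wave equation $\partial_t^2u+Hu=0$ with initial data
$(\varphi_j,0)$. It is smooth and real-valued, and by finite propagation speed (see, e.g.,~\cite{CGT})
it is supported in $B_{|t|+1/j}(o)$. By~\eqref{eq:eigen}, its transform solves
$\partial_t^2\hat u=z^2\hat u$, so it equals $\cosh(zt)\hat\varphi_j(z,v)$. Therefore, $k_j$ is supported
in $B_{r+1/j}(o)$, and
$$
\hat k_j(z,v)=\Phi(z)\,\hat\varphi_j(z,v).
$$
By \eqref{eq:norm} and the Cauchy-Schwarz inequality on~$S_oM$, we have
$\int_0^\infty|\Phi(i\lambda)|^2\omega(\lambda)\,d\lambda\le\|f\|^2$. So \eqref{eq:norm} and dominated
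convergence show that $(k_j)$ is a Cauchy sequence in $L^2(M)$. Its limit~$k$ has the required properties.
\end{proof}

\medskip
\noindent
{\bf Proof of Theorem~\ref{thm:convex}:}

\noindent
Let $o\in M$ and $r>0$. Let $\chi$ be the characteristic function of $B_r(o)$, and let $\Phi$ and~$k$ be
associated with $f:=\chi$ as in Lemma~\ref{lem:average}. We compute $\|\chi-k\|^2$ in two ways.

On the one hand, $\hat k(z,v)=\Phi(z)$ is the mean value of $\hat\chi(z,\cdot)$ with respect to~$\mu$.
So \eqref{eq:norm} gives
\begin{align*}
\|\chi-k\|^2&=\int_0^\infty\Bigl(\int_{S_oM}|\hat\chi(i\lambda,v)|^2\,d\mu(v)-|\Phi(i\lambda)|^2\Bigr)\omega(\lambda)\,d\lambda\\
&=\vol B_r(o)-\|k\|^2.
\end{align*}
On the other hand, evaluating a transform at $z=-\rho$ just gives the integral of the function. Hence
$\int_Mk=\Phi(-\rho)=\vol B_r(o)$. Since $k$ is supported in $\overline{B_r(o)}$, we get
$$
\|\chi-k\|^2=\vol B_r(o)-2\int_Mk+\|k\|^2=\|k\|^2-\vol B_r(o).
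$$
Adding the two equations, we conclude that $\chi=k$.

In particular, $\hat\chi(z,v)$ does not depend on~$v$. This holds for every $r>0$. Differentiating with
respect to~$r$, we see that for all $r>0$ and $s\in\R$, the integral
$$
I(r,s):=\int_{\partial B_r(o)}e^{-sb_v}
$$
is independent of $v\in S_oM$.

On $\partial B_r(o)$ we have $b_v\ge-r$. Equality at $\gamma_u(r)$ forces $b_v$ to decrease with unit speed
along $\gamma_u|_{[0,r]}$, and thus $u=v$. So $\gamma_v(r)$ is the only minimum point of $b_v$ on this sphere.
At this point, $\nabla b_v$ is the inward unit normal, and the Hessian of the restriction of $b_v$ to the
sphere is the positive definite endomorphism $\sigma_v(r)+U_v(r)$. Laplace's method and Lemma~\ref{lem:basic}(ii) yield
$$
\lim_{s\to\infty}\Bigl(\frac s{2\pi}\Bigr)^{m/2}e^{-sr}I(r,s)
=\det\bigl(\sigma_v(r)+U_v(r)\bigr)^{-1/2}=\bigl(e^{-hr}\theta_v(r)\bigr)^{1/2}.
$$
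Hence $\theta_v(r)$ is independent of $v\in S_oM$. Since $o$ was arbitrary, $M$ is harmonic.
\hfill\qed

\section{Proof of the Main Theorem}
\label{sec:proof}

\noindent
We no longer assume~\eqref{eq:convex}. The proof of the Main Theorem~\ref{thm:main} consists in deriving this
inequality from nonpositive curvature. We start with a regularity statement. It rests on the fact that finitely many
Busemann functions determine the metric near a point.

\begin{lemma}
\label{lem:regular}
An asymptotically harmonic manifold is real analytic in harmonic coordinates. If its curvature
tensor~$R$ is bounded, then so is~$\nabla R$.
\end{lemma}

\begin{proof}
Let $e_1,\ldots,e_n$ be an orthonormal basis of $T_xM$. Let $b_1,\ldots,b_N$, $N=n(n+1)/2$, be the
Busemann functions of the vectors $e_i$ and $(e_i+e_j)/\sqrt2$, $i<j$. In harmonic coordinates around~$x$ they satisfy
\begin{equation}
\label{eq:system}
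\sum_{i,j}g^{ij}\,\partial_ib_\alpha\,\partial_jb_\alpha=1,\qquad
\sum_{i,j}g^{ij}\,\partial_i\partial_jb_\alpha=h\qquad(\alpha=1,\ldots,N).
\end{equation}
The tensors $db_\alpha\otimes db_\alpha$ form a basis of the symmetric $2$-tensors at~$x$, and hence at
nearby points. So the first group of equations expresses the $g^{ij}$ as rational functions of the first derivatives
of $b_1,\ldots,b_N$. The second group then becomes a quasilinear elliptic system with diagonal principal part and
analytic coefficients. Smooth solutions of such systems are real analytic by Morrey's theorem~\cite{Mo}. Thus the
$b_\alpha$ and the $g^{ij}$ are real analytic. The transition maps between harmonic charts are then analytic as well,
since their components are harmonic functions.

Now let $R$ be bounded. The injectivity radius of~$M$ is infinite. By~\cite{JK}, each point is the center of a harmonic
chart of uniform size in which $(g_{ij})$ is uniformly positive definite and uniformly bounded in $C^{1,1/2}$.
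Schauder estimates and the second group of equations in~\eqref{eq:system} bound the $b_\alpha$ in $C^{3,1/2}$ on a smaller ball.
On a ball of uniform size, the first group is therefore a uniformly invertible linear system for the~$g^{ij}$, and
it bounds them in $C^{2,1/2}$. Repeating the argument once, we bound the metric in $C^{3,1/2}$. Hence $\nabla R$ is bounded.
\end{proof}

Now let $M$ be a Hadamard manifold. We will use the following standard facts; see~\cite{BGS}.
Busemann functions are convex. The integral curves of $-\nabla b_v$ are exactly the unit speed geodesics asymptotic to~$\gamma_v$,
and their Busemann functions differ from~$b_v$ by constants. Two distinct complete geodesics at bounded distance from each other bound a
flat, totally geodesic strip. The {\it rank\/} of $v\in SM$ is the dimension of the space of parallel Jacobi
fields along~$\gamma_v$, and the rank of~$M$ is the minimum of these numbers.

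\begin{proposition}
\label{prop:rank}
An asymptotically harmonic Hadamard manifold with $h>0$ has rank one.
\end{proposition}

\begin{proof}
Assume that the rank of $M$ is at least two. By a {\it flat\/} we mean a totally geodesic, isometrically embedded
euclidean plane.

\smallskip
{\it Step 1: A smooth family of flats.}
For $v\in S_xM$, let $\mathcal F(v)\subset T_xM$ be the space of initial values of parallel Jacobi fields
along~$\gamma_v$. Denote by $Y_t$ the parallel translate of $Y\in T_xM$ along~$\gamma_v$. The curvature is nonpositive,
and $M$ is analytic by Lemma~\ref{lem:regular}. So $\mathcal F(v)$ is the null space of the semidefinite quadratic form
$$
Y\longmapsto\int_{-1}^1\langle R(Y_t,\dot\gamma_v)\dot\gamma_v,Y_t\rangle\,dt,
$$
which depends smoothly on~$v$. Near a vector $v_0\in S_{x_0}M$ of minimal rank, $\mathcal F$ is therefore a
smooth vector bundle. On a neighborhood $\mathcal U$ of~$v_0$ in~$SM$ we choose a smooth section~$X$ of $\mathcal F$ with
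$|X(v)|=1$ and $X(v)\perp v$.

We claim that for each $v\in\mathcal U$, the map
$$
\Psi_v:\R^2\ni p\longmapsto\exp\bigl(p_1v+p_2X(v)\bigr)\in M
$$
parametrizes a flat isometrically. Let $v(\tau)$ be the integral curve of the horizontal lift of~$X$ with $v(0)=v$.
The Jacobi field $\partial_\tau\gamma_{v(\tau)}$ has initial value $X(v(\tau))$ and initial derivative zero. So it is
parallel and has length one. Hence $\gamma_{v(\tau)}$ stays at bounded distance from~$\gamma_v$, and for small $\tau\ne0$ the two geodesics
bound a flat strip. By analyticity, this strip extends to a flat. As $\tau\to0$, the tangent planes of these flats
at $\gamma_v(0)$ converge to the span of $v$ and~$X(v)$. This proves the claim.

\smallskip
{\it Step 2: A finite-dimensional space of functions.}
Differentiating $v\mapsto\Psi_v$ at~$v_0$, we obtain a finite-dimensional space $\mathcal V$ of vector fields
along~$\Psi_{v_0}$. Let $\mathcal E\subset C^\infty(\R^2)$ be the span of the functions obtained by evaluating the volume
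form of~$M$ on $n$ fields from~$\mathcal V$. Then $\dim\mathcal E<\infty$.

Let $e=(e_1,e_2)$ be a unit vector so close to $(1,0)$ that the map $v\mapsto u_e(v):=e_1v+e_2X(v)$ is a local
diffeomorphism of~$SM$ at~$v_0$. Let $b$ be the Busemann function of $u_e(v_0)$. For $x$ near~$x_0$, the equation
$u_e(v(x))=-\nabla b(x)$ defines a smooth unit vector field $x\mapsto v(x)\in S_xM$ with $v(x_0)=v_0$. Put
$$
\Lambda_p(x):=\Psi_{v(x)}(p)\qquad(p\in\R^2),
$$
and let $E_e(p)$ be the Jacobian determinant of $\Lambda_p$ at~$x_0$. Then $E_e\in\mathcal E$, and $E_e(0)=1$ because
$\Lambda_0$ is the identity.

The line $t\mapsto\Lambda_{te}(x)$ is an integral curve of $-\nabla b$. The lines $t\mapsto\Lambda_{p+te}(x)$ are parallel
to it in a flat, so they are integral curves of $-\nabla b$ as well. Thus $\Lambda_{p+te}$ is the composition of $\Lambda_p$ with the
time~$t$ map of the flow of $-\nabla b$, whose Jacobian determinant is~$e^{-ht}$. We conclude that
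\begin{equation}
\label{eq:transport}
(\partial_e+h)E_e=0\quad\text{on }\R^2.
\end{equation}

\smallskip
{\it Step 3: A contradiction.}
There are infinitely many vectors $e$ as in Step~2. Choose a finite set~$A$ of them for which the span of
$\{E_e\mid e\notin A\}$ has the smallest possible dimension. This span does not change when finitely many further vectors are
added to~$A$. Fix $e^0\notin A$. Then there are disjoint finite sets $I$ and~$I'$, neither containing~$e^0$, such that
$E_{e^0}$ lies in the span of $\{E_e\mid e\in I\}$ and also in the span of $\{E_e\mid e\in I'\}$.
By~\eqref{eq:transport}, the function $E_{e^0}$ is annihilated by the three constant coefficient operators
$$
\partial_{e^0}+h,\qquad\prod_{e\in I}(\partial_e+h),\qquad\prod_{e\in I'}(\partial_e+h).
$$
A common zero $\zeta\in\C^2$ of the corresponding polynomials would satisfy $\langle e,\Re\zeta\rangle=-h$ for
three distinct unit vectors~$e$. This is impossible, since $h\ne0$ and a line meets the unit circle in at most two points.
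By the Nullstellensatz, the three polynomials generate the unit ideal. So $E_{e^0}=0$, contradicting $E_{e^0}(0)=1$.
\end{proof}

The last ingredient is the following part of the theorem of Knieper and Peyerimhoff mentioned in the Introduction.

\begin{theorem}[see \cite{KP}]
\label{thm:KP}
Let $M$ be an asymptotically harmonic manifold such that $R$ and $\nabla R$ are bounded. If $M$ has rank one,
then its geodesic flow is Anosov with respect to the Sasaki metric on~$SM$.
\end{theorem}

In~\cite{KP}, the rank of $v$ is defined as $1+\dim\ker(U_v(0)+U_{-v}(0))$. For Hadamard manifolds this agrees with
the definition above, because bounded Jacobi fields are parallel.

\medskip
\noindent
{\bf Proof of the Main Theorem~\ref{thm:main}:}

\noindent
Let $M$ be an asymptotically harmonic Hadamard manifold. By Lemma~\ref{lem:basic}(i) we have $\Ric\ge-h^2g$.
Since all sectional curvatures are nonpositive, they lie in $[-h^2,0]$. If $h=0$, then $M$ is flat, and thus harmonic.

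Let $h>0$. By Lemma~\ref{lem:regular}, Proposition~\ref{prop:rank}, and Theorem~\ref{thm:KP}, the geodesic flow is Anosov.
Let $v\in SM$, and let $Y\perp v$ be a unit vector. There is exactly one Jacobi field $J$ along~$\gamma_v$ with $J(0)=Y$ which is bounded on
$[0,\infty)$. It satisfies $J'(0)=-U_v(0)Y$, and in particular $|J'(0)|\le h$. These fields span the stable bundle of the
flow. So there is $T>0$, independent of $v$ and~$Y$, such that $|J(T)|\le1/2$. Since $t\mapsto|J(t)|$ is convex,
$$
\langle U_v(0)Y,Y\rangle=-\frac d{dt}\Big|_{t=0}|J(t)|\ge\frac{1-|J(T)|}T\ge\frac1{2T}.
$$
For any point $x$, the function $b_v$ differs by a constant from the Busemann function of $-\nabla b_v(x)$. So the same
bound holds for $\Hess b_v$ at~$x$. Thus \eqref{eq:convex} is satisfied with $a=1/(2T)$, and $M$ is harmonic by Theorem~\ref{thm:convex}.
\hfill\qed

\begin{remark}
\label{rem:open}
Once the formula~\eqref{eq:planch} is available, Lemma~\ref{lem:average} and the comparison with the volume of
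balls make no use of convexity. The inequality~\eqref{eq:convex} is needed in order to prove that formula, most importantly in
Lemma~\ref{lem:radiation}, which excludes eigenvalues and other parts of the spectrum that are invisible in the leading coefficient at
infinity. We do not know a substitute for this lemma if the horospheres fail to be convex, even when the geodesic flow is Anosov.
\end{remark}

\begin{thebibliography}{99}

\bibitem{An} A. Ancona, \emph{Negatively curved manifolds, elliptic operators, and the Martin boundary},
Ann. of Math. (2) \textbf{125} (1987), 495--536.

\bibitem{AnS} M.T. Anderson, R. Schoen, \emph{Positive harmonic functions on complete manifolds of negative curvature},
Ann. of Math. (2) \textbf{121} (1985), 429--461.

\bibitem{AS} T. Arias-Marco, D. Schueth, \emph{Local symmetry of harmonic spaces as determined by the spectra of small
geodesic spheres}, Geom. Funct. Anal. \textbf{22} (2012), 1--21.

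\bibitem{BBE} W. Ballmann, M. Brin, P. Eberlein, \emph{Structure of manifolds of nonpositive curvature.~I},
Ann. of Math. (2) \textbf{122} (1985), 171--203.

\bibitem{BGS} W. Ballmann, M. Gromov, V. Schroeder, \emph{Manifolds of nonpositive curvature},
Progress in Mathematics 61, Birkh\"auser, Boston, 1985.

\bibitem{BFL} Y. Benoist, P. Foulon, F. Labourie, \emph{Flots d'Anosov \`a distributions stable et instable
diff\'erentiables}, J. Amer. Math. Soc. \textbf{5} (1992), 33--74.

\bibitem{Be} A.L. Besse, \emph{Manifolds all of whose geodesics are closed},
Ergebnisse der Mathematik und ihrer Grenzgebiete 93, Springer-Verlag, Berlin/New York, 1978.

\bibitem{BCG} G. Besson, G. Courtois, S. Gallot, \emph{Entropies et rigidit\'es des espaces localement sym\'etriques
de courbure strictement n\'egative}, Geom. Funct. Anal. \textbf{5} (1995), 731--799.

\bibitem{BKP} K. Biswas, G. Knieper, N. Peyerimhoff, \emph{The Fourier transform on harmonic manifolds of purely
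exponential volume growth}, J. Geom. Anal. \textbf{31} (2021), 126--163.

\bibitem{CS} P. Castillon, A. Sambusetti, \emph{On asymptotically harmonic manifolds of negative curvature},
Math. Z. \textbf{277} (2014), 1049--1072.

\bibitem{CGT} J. Cheeger, M. Gromov, M. Taylor, \emph{Finite propagation speed, kernel estimates for functions of the
Laplace operator, and the geometry of complete Riemannian manifolds}, J. Differential Geom. \textbf{17} (1982), 15--53.

\bibitem{CY} S.Y. Cheng, S.-T. Yau, \emph{Differential equations on Riemannian manifolds and their geometric
applications}, Comm. Pure Appl. Math. \textbf{28} (1975), 333--354.

\bibitem{DaR} M. Dafermos, I. Rodnianski, \emph{A new physical-space approach to decay for the wave equation with
applications to black hole spacetimes}, XVIth International Congress on Mathematical Physics, 421--432,
World Scientific, Hackensack, 2010.

\bibitem{DR} E. Damek, F. Ricci, \emph{A class of nonsymmetric harmonic Riemannian spaces},
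Bull. Amer. Math. Soc. (N.S.) \textbf{27} (1992), 139--142.

\bibitem{FG} M.A. Fiol, E. Garriga, \emph{From local adjacency polynomials to locally pseudo-distance-regular graphs},
J. Combin. Theory Ser. B \textbf{71} (1997), 162--183.

\bibitem{FL} P. Foulon, F. Labourie, \emph{Sur les vari\'et\'es compactes asymptotiquement harmoniques},
Invent. Math. \textbf{109} (1992), 97--111.

\bibitem{He} J. Heber, \emph{On harmonic and asymptotically harmonic homogeneous spaces},
Geom. Funct. Anal. \textbf{16} (2006), 869--890.

\bibitem{HKS} J. Heber, G. Knieper, H.M. Shah, \emph{Asymptotically harmonic spaces in dimension 3},
Proc. Amer. Math. Soc. \textbf{135} (2007), 845--849.

\bibitem{JK} J. Jost, H. Karcher, \emph{Geometrische Methoden zur Gewinnung von a-priori-Schranken f\"ur harmonische
Abbildungen}, Manuscripta Math. \textbf{40} (1982), 27--77.

\bibitem{Kn12} G. Knieper, \emph{New results on noncompact harmonic manifolds},
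Comment. Math. Helv. \textbf{87} (2012), 669--703.

\bibitem{Kn16} G. Knieper, \emph{A survey on noncompact harmonic and asymptotically harmonic manifolds},
Geometry, topology, and dynamics in negative curvature, London Math. Soc. Lecture Note Ser. 425,
Cambridge University Press, Cambridge, 2016.

\bibitem{KP} G. Knieper, N. Peyerimhoff, \emph{Geometric properties of rank one asymptotically harmonic manifolds},
J. Differential Geom. \textbf{100} (2015), 507--532; see also \emph{Noncompact asymptotically harmonic manifolds},
arXiv:1307.0629.

\bibitem{Le} F. Ledrappier, \emph{Harmonic measures and Bowen-Margulis measures},
Israel J. Math. \textbf{71} (1990), 275--287.

\bibitem{Mo} C.B. Morrey, Jr., \emph{On the analyticity of the solutions of analytic non-linear elliptic systems of
partial differential equations.~I}, Amer. J. Math. \textbf{80} (1958), 198--218.

\bibitem{Ni} Y. Nikolayevsky, \emph{Two theorems on harmonic manifolds},
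Comment. Math. Helv. \textbf{80} (2005), 29--50.

\bibitem{RS} A. Ranjan, H. Shah, \emph{Busemann functions in a harmonic manifold},
Geom. Dedicata \textbf{101} (2003), 167--183.

\bibitem{SS} V. Schroeder, H. Shah, \emph{On 3-dimensional asymptotically harmonic manifolds},
Arch. Math. (Basel) \textbf{90} (2008), 275--278.

\bibitem{Zi} A.M. Zimmer, \emph{Compact asymptotically harmonic manifolds},
J. Mod. Dyn. \textbf{6} (2012), 377--403.

\end{thebibliography}
\end{document}
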